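\documentclass[letterpaper,12pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true,citecolor=blue,linktocpage]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\Hess}{\mathfrak{H}}
\newcommand{\Spr}{\mathcal{S}}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Coind}{Coind}
\DeclareMathOperator{\Fl}{Fl}

\begin{document}

\title[Cohomology rings of Springer fibers for the classical groups]{Cohomology rings of Springer fibers and Hessenberg varieties for the classical groups}
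\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We determine the complex cohomology ring of every Springer fiber and every Hessenberg variety for the symplectic and special orthogonal groups. These rings are usually not generated by Chern classes, so no analogue of the Tanisaki ideal can present them. For a distinguished nilpotent we prove that the ring is the direct sum of a generalized Tanisaki quotient, at most one further cyclic module, and an ideal whose square is zero, and we compute all remaining products. The ring for an arbitrary nilpotent is the associated graded ring of an explicit filtration on a ring induced from the distinguished case. Finally, the cohomology ring of a Hessenberg variety is the ring of Weyl group invariants in the tensor product of the Springer ring with a ring of splines. This gives, for these groups, the two-parameter description that Mbirika and Tymoczko asked for in type~A.
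\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Springer fibers are the subvarieties $\B_e$ of a flag variety $\B$ that consist of the flags preserved by a nilpotent matrix $e$. Their cohomology carries Springer's representations of the Weyl group $W$. For the general linear group, De Concini--Procesi \cite{DP} and Tanisaki \cite{Ta} computed the ring $H^*(\B_e)$: it is the quotient of $S=\C[x_1,\ldots,x_n]$ by the Tanisaki ideal.

Hessenberg varieties \cite{DPS} enlarge Springer fibers by relaxing the condition on the flag. Mbirika and Tymoczko asked for a description of their cohomology rings that depends on both the nilpotent and the Hessenberg condition, and that specializes to Tanisaki's \cite[Section 7]{MT}. The regular nilpotent case was settled in \cite{AHHM}, and in all Lie types in \cite{AHMMS}. Presentations for the minimal nilpotent orbit in type A are given in \cite{Ga}.

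We study both families for the symplectic and orthogonal groups, where the problem is already open for Springer fibers. The difficulty is that $H^*(\B)\to H^*(\B_e)$ is surjective only for a short list of Jordan types (see \cite[Introduction]{Ho}). In the surjective case the ring has been described in \cite{Ca}, \cite{GM}, \cite{KuP}, \cite{Ho}. It is also known for nilpotents with two Jordan blocks \cite{ES}, \cite{SW}. In general, Kato determined $H^*(\B_e)$ as a \emph{module} over $W\ltimes S$ \cite{K1}. To our knowledge, the products of classes that do not come from $\B$ have not been computed.

The essential case is that of a distinguished nilpotent. Its centralizer contains no nontrivial torus, so localization is not available. The centralizer does contain a finite group $A$ of sign changes, and we write $H^*(\B_e)=\bigoplus_\phi K_\phi$ according to the characters of $A$. We prove the following.
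\begin{enumerate}
\item The invariant subring $K_1$ is the quotient of $S$ by the annihilator of an explicit set of Specht polynomials, just as in type A (Corollary~\ref{cor:cyclic}).
\item There is at most one \emph{exceptional} character $\epsilon$, and $K_\phi\cdot K_{\phi'}=0$ whenever $\phi,\phi'\notin\{1,\epsilon\}$ (Theorem~\ref{thm:squarezero}).
\item The $S$-module $K_\epsilon$ is generated by one class $y$, and we compute multiplication by $y$. This determines the ring (Theorem~\ref{thm:distinguished}).
\item For an arbitrary nilpotent, $H^*(\B_e)$ is the associated graded ring of an explicit filtration on a ring induced from the distinguished case (Theorem~\ref{thm:levi}).
\item For every element $X$ of the Lie algebra and every Hessenberg space $H$, there is a ring isomorphism
\[H^*(\Hess(X,H))\cong \big(M_H\otimes_S H^*(\B_X)\big)^W,\]
where $M_H$ is an explicit ring of splines on $W$ (Theorem~\ref{thm:hess}).
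\end{enumerate}

The main result is (2). To prove it, we detect products on subvarieties that come from Lusztig--Spaltenstein induction \cite{LS} and have a type A flag variety as a factor. On that factor both classes land in the Tanisaki ideal of the minimal nilpotent orbit, and we show that this ideal has square zero.

Two of our other steps extend known ideas. The filtration in (4) refines the localization argument of \cite{GM}, \cite{KuP}, \cite{L3}, \cite{Tr}. The additive form of (5) follows from work of B\u{a}libanu--Crooks \cite{BC} and Precup--Sommers \cite{PS}; what is new is the ring structure.

Our answer is an algebraic model built by linear algebra from the Springer correspondence. It is not a minimal list of generators and relations. We work over $\C$ and do not treat the exceptional groups.

\section{Combinatorial preliminaries}\label{sec:prelim}

In this section, we introduce the sign vectors that index the pieces of the cohomology and the modules that describe these pieces. Section~\ref{sec:geom} lists the facts from Springer theory that we use.

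Throughout, $G$ has rank $n$ and is either $Sp(V)$ (type C) or $SO(V)$, with $\dim V$ odd (type B) or even (type D). We fix a maximal torus and a Borel subgroup $T\subset B$, and identify $\operatorname{Sym}(\mathfrak t^*)$ with $S$. Let $W_n$ be the group of signed permutations. The Weyl group $W$ equals $W_n$ in types B and C and has index two in type D.

\subsection{Sign vectors, breaks, and turns}

\begin{definition}[Good and distinguished partitions]
A partition $\lambda=(\lambda_1\ge\cdots\ge\lambda_m>0)$ of $\dim V$ is \emph{good} if its parts are all even in type C, and all odd in types B and D. It is \emph{distinguished} if, in addition, its parts are distinct. We put $p=\lceil m/2\rceil$, $q=\lfloor m/2\rfloor$, and
\begin{equation}\label{eq:dim}
d_\lambda=\tfrac12\sum_j(j-1)\lambda_j\ \text{ (type C)},\qquad d_\lambda=\tfrac12\sum_j(j-1)\lambda_j-\tfrac q2\ \text{ (types B, D)}.
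\end{equation}
\end{definition}

\begin{definition}[Sign vector, break, turn]
A \emph{sign vector} is an element $\phi\in\{\pm1\}^m$. In types B and D we identify $\phi$ with $-\phi$. An index $1\le k<m$ is a \emph{break} of $\phi$ if $\phi_k\ne\phi_{k+1}$, and a \emph{turn} otherwise. The \emph{word} of $\phi$ is $\sigma=(\sigma_1,\ldots,\sigma_m)$, where $\sigma_j=(-1)^{j-1}\phi_j$. We call $\phi$ \emph{balanced} if $\sum_j\sigma_j\in\{0,1\}$, for a suitable choice of representative in types B and D.
\end{definition}

Thus the turns are the places where the word changes its letter. A balanced word has $p$ plus signs and $q$ minus signs.

\begin{definition}[The bipartition of a sign vector]
Let $c=0,\frac12,1$ in types D, C, B respectively. For distinguished $\lambda$ and balanced $\phi$, put
\begin{equation}\label{eq:gamma}
\gamma_j=\frac{\lambda_j-1}{2}+\sigma_j(\sigma_1+\cdots+\sigma_j-c).
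\end{equation}
Then $\chi(\phi)=(\alpha;\beta)$, where $\alpha$ lists the $\gamma_j$ with $\sigma_j=1$ and $\beta$ lists the others.
\end{definition}

We call a bipartition $(\alpha;\beta)$ of $n$ \emph{short} if $\alpha$ has at most $p$ parts and $\beta$ has at most $q$ parts. Its \emph{symbol} is the multiset consisting of the numbers $\alpha_i-2i+c$ for $i\le p$ and $\beta_i-2i-c$ for $i\le q$. By \eqref{eq:gamma}, the entry of the symbol of $\chi(\phi)$ that comes from $\gamma_j$ is $(\lambda_j-1)/2-j$.

\begin{definition}[Exceptional sign vector]
Let $\lambda$ be distinguished. In type C with $m=2q$, put $\epsilon=(-1,\ldots,-1)$ and $\delta=q$. In type B with $m=2q+1\ge3$ and $\lambda_m=1$, put $\epsilon=(-1,\ldots,-1,1)$ and $\delta=2q$. In all other cases there is no exceptional sign vector, and statements about $\epsilon$ are to be omitted.
\end{definition}

\begin{example}\label{ex:642}
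Let $\lambda=(6,4,2)$ in type C. The balanced words are ${+}{-}{+}$, ${+}{+}{-}$ and ${-}{+}{+}$. Their bipartitions are $(31;2)$, $(33;\emptyset)$ and $(11;4)$.
\end{example}

\subsection{Specht polynomials and trace modules}

Bipartitions $\chi$ of $n$ index the irreducible representations $L_\chi$ of $W_n$. The trivial representation is $(n;\emptyset)$, and $\kappa=(\emptyset;n)$ is the character of $x_1\cdots x_n$. Tensoring with $\kappa$ exchanges $\alpha$ and $\beta$.

\begin{definition}[The ideal $I_\chi$]
Fill the boxes of $\chi=(\alpha;\beta)$ with $1,\ldots,n$. The \emph{Specht polynomial} of the filling is the product of the $x_i^2-x_j^2$ for $i<j$ in a common column, and of the $x_i$ for $i$ in $\beta$. Let $D_\chi$ be the span of all partial derivatives of all Specht polynomials of shape $\chi$, graded by the number of differentiations. Let $I_\chi\subset S$ be the annihilator of $D_\chi$, where $x_i$ acts as $\partial/\partial x_i$.
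\end{definition}

The Specht polynomials span a copy of $L_\chi$, and $D_\chi$ is dual to $S/I_\chi$. The same construction for the symmetric group gives the Tanisaki ideal.

For an irreducible representation $\chi$ of $W$, let $d(\chi)$ be the dimension of the Springer fiber to which $\chi$ is attached by the Springer correspondence.

\begin{definition}[Trace module \cite{K1}]
Let $E_\chi$ be the quotient of $S\otimes L_\chi$ by the submodule generated by all $W$-isotypic components of positive degree whose type $\chi'$ satisfies $d(\chi')\ge d(\chi)$.
\end{definition}

We record graded characters of $W_n$ as symmetric functions in two alphabets $X_+$ and $X_-$. A copy of $L_{(\alpha;\beta)}$ in degree $j$ contributes $t^js_{(\alpha;\beta)}$, where $s_{(\alpha;\beta)}=s_\alpha(X_+)s_\beta(X_-)$. Let $\Psi$ be multiplication by the virtual representation $\sum_i(-t)^i\wedge^i\mathfrak t^*$. It is the plethystic substitution $X_\pm\mapsto X_\pm-tX_\mp$. By the Koszul complex, $\Psi(\ch E)$ is the alternating sum of the generators in a minimal projective resolution of a graded $W\ltimes S$-module $E$.

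Order bipartitions by dominance of the sequences $(\alpha_1,\beta_1,\alpha_2,\beta_2,\ldots)$. Shoji conjectured \cite{Sh2}, and Kato proved \cite{K2}, that $\ch D_\chi$ is given by the Kostka functions attached to limit symbols. We need only the triangularity and orthogonality of those functions (see \cite{Sh2}, \cite{AH}), which then read as follows.

\begin{theorem}[Kato]\label{thm:limit}
The difference $\ch D_\chi-s_\chi$ involves only $s_{\chi'}$ with $\chi'>\chi$, and $\Psi(\ch D_\chi)$ involves no $s_{\chi'}$ with $\chi'>\chi$.
\end{theorem}

\subsection{Geometric interpretations}\label{sec:geom}

We view $\B=G/B$ as a variety of isotropic flags $F_1\subset F_2\subset\cdots$, and $x_i$ as the first Chern class of $F_i/F_{i-1}$. For $X\in\g$, let $\B_X$ be the variety of $X$-stable flags and put $K(X)=H^*(\B_X;\C)$. It vanishes in odd degrees \cite{DLP}, and by ``degree $j$'' we mean $H^{2j}$.

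If $\lambda$ is good, choose a nilpotent $e$ with an orthogonal decomposition $V=V_1\oplus\cdots\oplus V_m$ into Jordan blocks of sizes $\lambda_j$. Distinguished partitions give exactly the distinguished nilpotents. Let $A$ be the group of elements of $G$ that act on each $V_j$ by a sign $a_j$. Sign vectors correspond to characters of $A$ by $\phi(a)=\prod_{\phi_j=-1}a_j$. We write
\[K=K(e)=\bigoplus_\phi K_\phi.\]
Let $\iota_k\in A$ act by $-1$ on $V_k\oplus V_{k+1}$ and trivially on the other blocks. Then $k$ is a break of $\phi$ exactly when $\phi(\iota_k)=-1$. If $\lambda_k=\lambda_{k+1}$, then $\iota_k$ lies in a subgroup $SO_2$ of the centralizer of $e$, so it acts trivially on $K$.

We use the following known facts.

\begin{itemize}
\item[(G1)] The group $W$ acts on $K(X)$ by ring automorphisms. The action commutes with the centralizer of $X$, and $S\to K(X)$ is equivariant. See \cite{Tr}.

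\item[(G2)] Let $P$ be a parabolic subgroup with Levi factor $L$, and let $Z$ be the preimage in $\B_X$ of a closed subset of $G/P$. Then $W_L$ acts on $H^*(Z)$, compatibly with restriction and with the Leray spectral sequence. On a single fiber this is the Springer action for $L$. See \cite{BM}.

\item[(G3)] Let $X=X_s+X_n$ be the Jordan decomposition and $M=Z_G(X_s)$. Then $\B_X$ is a disjoint union of copies of the Springer fiber $\B^M_{X_n}$ of $M$, and $K(X)=\Coind_{W_M}^WH^*(\B^M_{X_n})$. For a central torus of $M$, the equivariant cohomology is obtained from this by adjoining the equivariant parameters, on which $W$ acts trivially.

\item[(G4)] (Springer correspondence \cite[Sections 12--13]{L1}.) Let $\lambda$ be good. Then $\dim\B_e=d_\lambda$. The top degree of $K_\phi$ is nonzero exactly when $\phi$ is balanced and has no break between equal parts. It is then irreducible, and for distinguished $\lambda$ it is $L_{\chi(\phi)}$. Every constituent of $K$ comes from a short bipartition. If a short bipartition $\chi$ has symbol $z_1\ge\cdots\ge z_m$, then $d(\chi)-\sum_j(j-1)z_j$ depends only on $m$ and the type. (In type D, we restrict representations of $W_n$ to $W$.)

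\item[(G5)] (Kato \cite[Section 3]{K1}.) For any nilpotent $e$, grade $H_*(\B_e)$ downward from the top. It is the direct sum of the $W\ltimes S$-modules $E_\chi$, where $\chi$ runs over the irreducible summands of the top homology. Moreover, no $S\otimes L_{\chi'}$ with $d(\chi')<d(\chi)$ occurs in the minimal projective resolution of $E_\chi$.
\end{itemize}

By (G5), every nonzero $S$-submodule of $K(e)$ meets the top degree. For distinguished $\lambda$, the module $K_\phi$ is dual to $E_{\chi(\phi)}$ if $\phi$ is balanced, and is zero otherwise.

\section{A character identity and two cyclic modules}\label{sec:char}

In this section, $\lambda$ is distinguished. We compute the graded character of $K_\phi$ and deduce that $K_1$ and $K_\epsilon$ are each generated by one element. Formulas of this kind are due to Shoji \cite{Sh1}, Waldspurger \cite{Wa} and La \cite{La}. We include a short proof of the version that we need.

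\begin{definition}[The function $H_\phi$]
For balanced $\phi$, let $H_\phi$ be the coefficient of $z^\gamma$ in
\begin{equation}\label{eq:gen}
\prod_{\substack{i<j\\ \sigma_i=\sigma_j}}\Big(1-\frac{z_j}{z_i}\Big)\prod_{\substack{i<j\\ \sigma_i\ne\sigma_j}}\Big(1-t\frac{z_j}{z_i}\Big)^{-1}\prod_{i=1}^m\sum_{r\ge0}h_r(X_{\sigma_i})z_i^r .
\end{equation}
\end{definition}

Regard a short bipartition as a vector in $\mathbb Z^m$, with $\alpha$ in the positions where $\sigma_j=1$ and $\beta$ in the others. Thus $\chi(\phi)$ is the vector $\gamma$. Let $U$ be the span of the $s_{\chi'}$ with $\chi'$ short and $d(\chi')<d_\lambda$. Let $U_0$ be the span of the $s_{\chi'}$ with $\chi'$ short and strictly dominating $\gamma$ as a vector.

\begin{lemma}\label{lem:H}
We have $U_0\subset U$ and $H_\phi\in s_{\chi(\phi)}+U_0[t]$. Moreover, $\Psi(H_\phi)$ has no term in $U$.
\end{lemma}

\begin{proof}
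Put $g_j=(\lambda_j-1)/2$ and $\rho=(-1,\ldots,-m)$. Put $\rho'_j=-i$ when position $j$ holds the $i$th occurrence of its letter. The symbol of a vector $\chi'$ is $\chi'+2\rho'+c\sigma$, and the symbol of $\gamma$ is the decreasing vector $g+\rho$. If $\chi'$ strictly dominates $\gamma$, then its symbol strictly majorizes $g+\rho$. So $U_0\subset U$ by (G4).

The first product in \eqref{eq:gen} turns the $h_r$ into Jacobi--Trudi determinants. The second adds positive roots of $GL_m$ to $\gamma$. Straightening a determinant can only increase partial sums. This proves the claim about $H_\phi$.

The coefficients of short bipartitions in $\Psi(H_\phi)$ can be read after specializing $X_\pm$ to $\{u_l:\sigma_l=\pm1\}$. The $i$th factor of the last product in \eqref{eq:gen} then becomes
\[\prod_{\sigma_l\ne\sigma_i}(1-tz_iu_l)\Big/\prod_{\sigma_l=\sigma_i}(1-z_iu_l).\]
Extract the coefficient of $z_1^{\gamma_1}$ by moving the contour outward. The poles that we cross are at $z_1=u_l^{-1}$ with $\sigma_l=\sigma_1$. At such a pole, the factors of \eqref{eq:gen} that join $z_1$ to $z_j$ cancel the variable $u_l$ from the $j$th factor. So we may repeat the process with $z_2,z_3,\ldots$, each time with one variable fewer. There is no residue at infinity at step $j$, because
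\[\gamma_j+\sigma_j(\sigma_j+\cdots+\sigma_m)=g_j+1+\sigma_j(\sigma_1+\cdots+\sigma_m-c)\ge1 .\]
The specialization of $\Psi(H_\phi)$ is therefore
\[\sum_{w\in S_p\times S_q}w\Bigg(u^\gamma\prod_{\substack{i<j\\ \sigma_i\ne\sigma_j}}\Big(1-t\frac{u_j}{u_i}\Big)\prod_{\substack{i<j\\ \sigma_i=\sigma_j}}\Big(1-\frac{u_j}{u_i}\Big)^{-1}\Bigg).\]

By Weyl's character formula, each $\chi'$ that occurs satisfies $\chi'+\rho'=w(\gamma-\theta+\rho')$. Here $w\in S_p\times S_q$, and $\theta$ is a sum of distinct positive roots that join opposite letters. The symbol of $\chi'$ is then a permutation of
\[g+\rho-\theta-(\rho'-w^{-1}\rho').\]
The term in parentheses is a sum of distinct positive roots that join equal letters. Subtracting a sum of distinct positive roots from $\rho$ gives a point in the convex hull of $S_m\rho$. Since $g$ is decreasing, the symbol of $\chi'$ is majorized by $g+\rho$. Hence $d(\chi')\ge d_\lambda$.
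\end{proof}

\begin{proposition}\label{prop:char}
For balanced $\phi$, the graded character of $E_{\chi(\phi)}$ is the restriction of $H_\phi$ to $W$.
\end{proposition}

\begin{proof}
By (G4), (G5) and Lemma~\ref{lem:H}, both characters lie in $s_{\chi(\phi)}+U[t]$, and neither image under $\Psi$ has a term in $U$. Since $\Psi$ is the identity modulo $t$, the lowest term of their difference vanishes, so they are equal. In type D the space $U$ is stable under tensoring with $\kappa$. The same argument then applies to the span of the constituents of its restriction to $W$.
\end{proof}

\begin{corollary}\label{cor:cyclic}
The map $S\to K$ induces a ring isomorphism $S/I_{\chi(1)}\cong K_1$. The module $K_\epsilon$ is generated over $S$ by a class $y$ of degree $\delta$ on which $W$ acts by $\kappa$. The annihilator of $y$ is $I_{\chi(\epsilon)\otimes\kappa}$.
\end{corollary}

\begin{proof}
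The word of $\phi=1$ alternates, so $U_0$ is the span of the $s_{\chi'}$ with $\chi'>\chi(1)$. Theorem~\ref{thm:limit}, Lemma~\ref{lem:H} and the argument of Proposition~\ref{prop:char}, applied to $U_0$, give $H_1=\ch D_{\chi(1)}$.

For $\phi=\epsilon$, the first $2q$ letters are ${-}{+}\cdots{-}{+}$. In type B there is one more letter, with $\gamma_m=0$. So $U_0\otimes\kappa$ is the span of the $s_{\chi'}$ with $\chi'>\chi(\epsilon)\otimes\kappa$. The same argument gives $H_\epsilon=\ch(D_{\chi(\epsilon)\otimes\kappa}\otimes\kappa)$.

In each case we have found a module that is generated by $L_{\chi(\phi)}$ and has the same character as $E_{\chi(\phi)}$. By the definition of the trace module, it is a quotient of $E_{\chi(\phi)}$, and hence isomorphic to it. Dualizing, we see that $K_\phi$ is cyclic with the stated annihilator. The Specht polynomials have degree $\sum_j(j-1)\gamma_j$. By \eqref{eq:dim} and \eqref{eq:gamma}, this is $d_\lambda$ for $\phi=1$ and $d_\lambda-\delta$ for $\phi=\epsilon$. So the generators have degrees $0$ and $\delta$.
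\end{proof}

\section{Vanishing of cup products}\label{sec:vanish}

This section proves our main result. We write $K_\phi K_{\phi'}$ for the span of all products. By (G1), it is a $W\ltimes S$-submodule of $K_{\phi\phi'}$. Proposition~\ref{prop:twobreaks} shows that it vanishes when both sign vectors have an early break, and Lemma~\ref{lem:cancel} controls the remaining cases.

\subsection{A Tanisaki ideal of square zero}

\begin{lemma}\label{lem:hook}
Let $k\ge2$, and let $R=H^*(\Fl_k)$ be the coinvariant algebra of $S_k$. The ideal $J=\bigcap_{j=1}^kx_jR$ satisfies $J^2=0$.
\end{lemma}

\begin{proof}
In $R$ we have $x_j^k=0$ and $x_j^{k-1}=\pm\prod_{i\ne j}x_i$. So the ideal $J'=\langle x_1^{k-1},\ldots,x_k^{k-1}\rangle$ satisfies $J'\subset J\subset\operatorname{Ann}J'$. Now $J'$ is the image of the Tanisaki ideal for the Jordan type $(2,1^{k-2})$, so it has codimension $k!/2$ \cite{Ta}. By Poincar\'e duality, $\dim\operatorname{Ann}J'=k!/2=\dim J'$. Hence $J=J'=\operatorname{Ann}J'$.
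\end{proof}

\subsection{Subvarieties that detect products}

Let $\lambda$ be distinguished, and let $v_j$ span the kernel of $e$ on $V_j$. Suppose that $k\le m$ and $\lambda_k\ge2$. Then $F=\langle v_1,\ldots,v_k\rangle$ is isotropic. The induced nilpotent $e'$ on $F^\perp/F$ has the good Jordan type
\[\lambda^{(k)}=(\lambda_1-2,\ldots,\lambda_k-2,\lambda_{k+1},\ldots,\lambda_m),\]
where a zero part is dropped. Put $K'=K(e')$ and
\[Y_k=\{F_\bullet\in\B_e:F_k=F\}\cong\Fl_k\times\B_{e'}.\]
By \eqref{eq:dim} we have $\dim Y_k=d_\lambda$. The group $A$ preserves $Y_k$ and acts trivially on $H^*(\Fl_k)$. So restriction maps $K_\phi$ into $H^*(\Fl_k)\otimes K'_\phi$.

\begin{definition}[Admissible index]
An index $k<m$ is \emph{admissible} for $\psi$ if it is a turn of $\psi$ or if $\lambda_k\ge\lambda_{k+1}+4$. The index $m$ is admissible if $\lambda_m\ge3$, or if $\lambda_m=2$ and $\psi_m=1$.
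\end{definition}

\begin{lemma}\label{lem:detect}
Let $\lambda$ be distinguished.
\begin{enumerate}
\item If $k$ is admissible for $\psi$, then no nonzero $W\ltimes S$-submodule of $K_\psi$ restricts to zero on $Y_k$.
\item If $K_\phi K_{\phi'}\ne0$ and $k$ is admissible for $\phi\phi'$, then $K'_\phi K'_{\phi'}\ne0$.
\item If $m\ge2$, then no nonzero $W\ltimes S$-submodule of $K$ restricts to zero on all of $Y_1,\ldots,Y_{m-1}$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), we may assume that $\psi$ is balanced. By (G4) and (G5), a nonzero submodule contains the whole top degree of $K_\psi$. Admissibility ensures that $\psi$ is balanced for $\lambda^{(k)}$ and has no break between equal parts. So $\psi$ occurs in the top homology of $Y_k$. This homology injects into the top homology of $\B_e$, since the dimensions agree. Hence the top degree of $K_\psi$ has nonzero restriction.

Part (2) follows by applying (1) to $K_\phi K_{\phi'}$. For (3), the largest such submodule is $A$-stable, and every balanced word of length at least two has a turn.
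\end{proof}

\begin{lemma}[Cancellation]\label{lem:cancel}
Let $\lambda$ be distinguished, suppose that $K_\phi K_{\phi'}\ne0$, and put $\psi=\phi\phi'$.
\begin{enumerate}
\item Every turn $k$ of $\psi$ is a turn of both $\phi$ and $\phi'$.
\item If we delete entries $k$ and $k+1$ of $\phi$ and $\phi'$ at such a turn, the corresponding product is nonzero for some distinguished partition with $m-2$ parts.
\item In type C, if $\psi_m=1$ then $\phi_m=\phi'_m=1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Apply Lemma~\ref{lem:detect}(2) at $k$ repeatedly, until parts $k$ and $k+1$ are equal. The product is still nonzero. Now $\iota_k$ acts trivially on cohomology, which proves (1). For (3), apply the same lemma at $m$ until the last block disappears.

To prove (2), let $e'$ be the nilpotent with two equal parts that we have just reached. Let $T'=SO_2$ act on the two equal blocks. It commutes with the subgroup $A''\subset A$ defined by $a_k=a_{k+1}=1$. The $T'$-fixed locus of $\B_{e'}$ is a disjoint union of $A''$-stable copies of $\B_{e''}$, where $e''$ is the distinguished nilpotent on the other blocks.

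Choose classes in $K(e')_\phi$ and $K(e')_{\phi'}$ with nonzero product. The odd cohomology vanishes, so they lift to $T'$-equivariant classes on which $A''$ acts by the same characters. The product of the lifts is nonzero, so its restriction to the fixed locus is nonzero by the localization theorem. Hence $K(e'')_\phi K(e'')_{\phi'}\ne0$.
\end{proof}

\begin{proposition}\label{prop:twobreaks}
Let $\lambda$ be distinguished, and let $k$ be a turn of $\phi\phi'$, or let $k=m$ be admissible for $\phi\phi'$. If each of $\phi$ and $\phi'$ has a break smaller than $k$, then $K_\phi K_{\phi'}=0$.
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:detect}(2), we may shrink the gaps until $\lambda_i=\lambda_{i+1}+2$ for all $i<m$. This does not change $\lambda_m$, so $k$ remains admissible.

Let $i<k$ be a break of $\phi$. The flags in $\B_e$ with $F_1=\C v_i$ form the Springer fiber of the nilpotent induced on $v_i^\perp/v_i$. For that nilpotent, blocks $i$ and $i+1$ have the same size. So $\iota_i$ acts trivially on the cohomology of this subvariety. Since $\phi(\iota_i)=-1$, the restriction of $K_\phi$ to it is zero.

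This subvariety meets $Y_k$ in the product of $\B_{e'}$ with a fiber of the map $\Fl_k\to\mathbb P^{k-1}$, $F_\bullet\mapsto F_1$. The kernel of restriction from $R=H^*(\Fl_k)$ to that fiber is $x_1R$. Therefore the restriction of $K_\phi$ to $Y_k$ lies in $x_1R\otimes K'$. By (G2), this restriction is stable under $S_k$, so it lies in $J\otimes K'$.

The same holds for $K_{\phi'}$. By Lemma~\ref{lem:hook}, the submodule $K_\phi K_{\phi'}$ restricts to zero on $Y_k$. It vanishes by Lemma~\ref{lem:detect}(1).
\end{proof}

\begin{theorem}\label{thm:squarezero}
Let $\lambda$ be distinguished. If $\phi,\phi'\notin\{1,\epsilon\}$, then $K_\phi K_{\phi'}=0$.
\end{theorem}

\begin{proof}
Suppose not. Then $\phi$, $\phi'$ and $\psi=\phi\phi'$ are balanced. A balanced sign vector without breaks is $1$ or $\epsilon$, so both $\phi$ and $\phi'$ have breaks. By Proposition~\ref{prop:twobreaks}, the index $m$ is not admissible for $\psi$. Thus $\lambda_m=1$ in types B and D, and $\psi_m=-1$ in type C.

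Let $\sigma$ be the word of $\psi$, and let $k$ be its last turn. By Proposition~\ref{prop:twobreaks} again, one of the factors, say $\phi'$, is constant on the positions $1,\ldots,k$.

Now delete the last pair of adjacent opposite letters from $\sigma$, and repeat as long as possible. By Lemma~\ref{lem:cancel}, the vector $\phi'$ takes equal values on the two positions deleted at each step. The positions after $k$ all carry the same letter. So they are deleted in increasing order, and each is paired with a position that is at most $k$. Since $\psi$ is balanced, at most one position survives.

The vector $\phi'$ is not constant, so the position $m$ must survive. Hence $m$ is odd, $\sigma_m=\sum_j\sigma_j$, and $m-1$ is the only break of $\phi'$. Type D is excluded because $m$ is even there. In type C we get $\psi_m=\sigma_m=1$, a contradiction. In type B we get $\phi'=\epsilon$, again a contradiction.
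\end{proof}

\section{The cohomology ring in the distinguished case}\label{sec:dist}

It remains to compute multiplication by the class $y$ of Corollary~\ref{cor:cyclic}. We do this on a subvariety where $y$ agrees, up to a locally constant factor, with a monomial in Chern classes.

\subsection{The exceptional class}

Assume that $\lambda$ has an exceptional sign vector, and put $d=d_\lambda$. Let $r=1$ in type C and $r=2$ in type B, so that $\delta=rq$. Let $W_\delta\subset W$ act on the last $\delta$ coordinates, and put
\[\xi=x_{n-\delta+1}\cdots x_n,\qquad \chi_0=(\emptyset;r^q),\qquad Z=\{F_\bullet\in\B_e:e^rF_{n-\delta}^\perp\subset F_{n-\delta}\}.\]
The proof of the next lemma uses the column removal of Kraft and Procesi \cite{KP}.

\begin{lemma}\label{lem:Z}
The variety $Z$ has dimension $d$, and $H_{2d}(Z)$ is $\chi_0$-isotypic under $W_\delta$. If $\phi$ and $\phi\epsilon$ are balanced, then $H_{2d}(Z)_\phi\ne0$. Moreover $y|_Z=\eta\,\xi$, where $\eta$ is a nowhere zero locally constant function on which $A$ acts by $\epsilon$.
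\end{lemma}

\begin{proof}
The space $V'=e^rV$ has the nondegenerate symmetric form $(e^ru,e^rv)'=(u,e^rv)$. The restriction of $e$ to $V'$ has the distinguished Jordan type $(\lambda_1-r,\ldots,\lambda_{2q}-r)$.

Let $F\subset V$ be $e$-stable and isotropic of dimension $n-\delta$. Then $\dim F^\perp/F=\dim\ker e^r$. If $e^rF^\perp\subset F$, a dimension count gives $\ker e^r\subset F^\perp$ and $e^rF^\perp=F$. So $F$ is a maximal isotropic subspace of $V'$. Conversely, an $e$-stable maximal isotropic subspace $F$ of $V'$ satisfies $F^\perp=(e^r)^{-1}F\supset F$.

Hence $Z$ maps onto the variety $\bar Z$ of $e$-stable complete isotropic flags in $V'$. This variety consists of two Springer fibers for $SO(V')$. An element $a\in A$ exchanges them exactly when $\epsilon(a)=-1$.

On $F^\perp/F$, the induced nilpotent has at most $m$ blocks, each of size at most $r$. So its Jordan type is $(1^{2q})$ in type C and $(2^{2q},1)$ in type B. Its centralizer is connected. Its Springer fiber $\B_0$ has dimension $rq^2$ and top homology $L_{\chi_0}$. Thus $Z\to\bar Z$ is a fiber bundle with fiber $\B_0$, and \eqref{eq:dim} gives $\dim Z=d$.

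If $\phi$ and $\phi\epsilon$ are balanced, then the first $2q$ letters of the word of $\phi$ have sum zero. By (G4), the character $\phi$ then occurs in the top homology of $\bar Z$. Together with (G2), this proves the claims about $H_{2d}(Z)$.

The nilpotent on $F^\perp/F$ is regular in a Levi subalgebra whose Weyl group is $S_r^q$. So $H^*(\B_0)$ is induced from the trivial representation of that group \cite{L3}, and it contains the character $\kappa$ of $W_\delta$ exactly once. This copy is spanned by $\xi$. Indeed, $\xi$ divides the Specht polynomials of shape $\chi_0$, and these span the top degree of $H^*(\B_0)$.

By the Leray spectral sequence, the $\kappa$-isotypic part of $H^*(Z)$ is therefore $\xi H^*(\bar Z)$. Comparing degrees gives $y|_Z=\eta\xi$ with $\eta\in H^0(\bar Z)_\epsilon$. So $\eta$ takes opposite values on the two components. It is nonzero, because $H_{2d}(Z)_\epsilon\ne0$ and $K_\epsilon=Sy$.
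\end{proof}

For balanced $\phi$, let $L_{\chi(\phi)}[\chi_0]$ be the $\chi_0$-isotypic part of $L_{\chi(\phi)}$ under $W_\delta$. Define
\[\Lambda_\phi=\text{the span of the $W$-translates of }\xi\cdot L_{\chi(\phi)}[\chi_0]\ \text{ in }E_{\chi(\phi)}.\]

\begin{proposition}\label{prop:y}
Suppose that $\phi$ and $\phi\epsilon$ are balanced. The transpose of $y\colon K_\phi\to K_{\phi\epsilon}$ is a map of $W\ltimes S$-modules $E_{\chi(\phi\epsilon)}\otimes\kappa\to E_{\chi(\phi)}$ that sends the generating subspace $L_{\chi(\phi\epsilon)}\otimes\kappa$ onto $\Lambda_\phi$. This property determines the map up to a nonzero scalar.
\end{proposition}

\begin{proof}
The transpose is cap product with $y$. Multiplication by $\eta$ maps $H_{2d}(Z)_{\phi\epsilon}$ isomorphically onto $H_{2d}(Z)_\phi$. So Lemma~\ref{lem:Z} gives
\[y\cap H_{2d}(Z)_{\phi\epsilon}=\xi\cap H_{2d}(Z)_\phi\quad\text{in }H_*(\B_e).\]
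Since $L_{\chi(\phi\epsilon)}$ is irreducible, the $W$-span of the left side is $y\cap L_{\chi(\phi\epsilon)}$.

The space $H_{2d}(Z)_\phi$ is a nonzero subspace of $L_{\chi(\phi)}[\chi_0]$. Write $\chi(\phi)=(\alpha;\beta)$. As $\beta$ has at most $q$ parts, the skew Schur function $s_{\beta/(r^q)}$ is a single Schur function. So $L_{\chi(\phi)}[\chi_0]$ is irreducible under $W_{n-\delta}\times W_\delta$. This group acts on $\xi$ by a character, so the $W$-span of the right side is $\Lambda_\phi$. The last claim follows from Schur's lemma.
\end{proof}

\subsection{Assembling the ring}

We now combine the results of the last three sections.

\begin{theorem}\label{thm:distinguished}
Let $e$ be a distinguished nilpotent of type B, C or D. Then
\[H^*(\B_e)\;=\;S/I_{\chi(1)}\ \oplus\ \big(S/I_{\chi(\epsilon)\otimes\kappa}\big)\,y\ \oplus\ N,\qquad N=\bigoplus_{\substack{\phi\text{ balanced}\\ \phi\ne1,\epsilon}}E_{\chi(\phi)}^{\,*},\]
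where the middle summand is present only if there is an exceptional sign vector. The first summand is a subring, and it acts on the others through their $S$-module structure. We have
\[N^2=0\qquad\text{and}\qquad y^2=0,\]
and $y$ acts on $N$ as in Proposition~\ref{prop:y}. These rules determine $H^*(\B_e)$ as a graded $S$-algebra with an action of $W\times A$.
\end{theorem}

\begin{proof}
The decomposition comes from (G5) and Corollary~\ref{cor:cyclic}, and $N^2=0$ is Theorem~\ref{thm:squarezero}.

Suppose that $yK_\phi\ne0$. By Lemma~\ref{lem:cancel}, we have $(\phi\epsilon)_m=-1$ in type C, and $m-1$ is a break of $\phi\epsilon$ in type B. This condition holds for exactly one member of each pair $\{\phi,\phi\epsilon\}$. So $y$ is nonzero in at most one direction between $K_\phi$ and $K_{\phi\epsilon}$. In particular $y^2=0$. It also follows that the scalars left open in Proposition~\ref{prop:y} can be absorbed by rescaling the summands of $N$.
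\end{proof}

\begin{example}
Let $\lambda=(6,4,2)$, as in Example~\ref{ex:642}. There is no exceptional sign vector. By Proposition~\ref{prop:char}, the ring $S/I_{(31;2)}$ has dimensions $1,6,20,44,45$ in degrees $0,\ldots,4$. The ideal $N$ consists of $L_{(1;5)}$ in degree $3$ and $L_{(11;4)}\oplus L_{(33;\emptyset)}$ in degree $4$.
\end{example}

\begin{example}
The exception in Theorem~\ref{thm:squarezero} is necessary. Let $\lambda=(8,6,4,2)$, so that $d_\lambda=10$ and $\delta=2$, and let $\phi$ have word ${+}{+}{-}{-}$. Then
\[H_\phi=s_{(44;11)}+t\,s_{(54;1)}+t^2s_{(55;\emptyset)},\qquad H_{\phi\epsilon}=s_{(\emptyset;55)}.\]
The degree-two part of $E_{\chi(\phi)}$ is fixed by all sign changes. It is therefore spanned by the $W$-translates of $x_9x_{10}L_{\chi(\phi)}[\chi_0]$, and $\Lambda_\phi\ne0$. So $y$ maps the degree-eight part of $K_\phi$ isomorphically onto $K_{\phi\epsilon}$.
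\end{example}

\section{Arbitrary Springer fibers and Hessenberg varieties}\label{sec:hess}

In this section, we pass from distinguished nilpotents to the general case. Let $\Spr$ be the Grothendieck--Springer sheaf on $\g$, an object of the $G$-equivariant derived category. It carries an action of $W\ltimes S$, and its stalk at $X$ has cohomology $K(X)$.

Both steps use specialization. Suppose that a torus $T'$ fixes $X$ and a point $X'$ sufficiently near $X$. For each equivariant complex $\mathcal G$ there is a specialization map $H^*_{T'}(\mathcal G_X)\to H^*_{T'}(\mathcal G_{X'})$, natural in $\mathcal G$. For $\mathcal G=\Spr$ it is a $W$-equivariant map of $S$-algebras. If a $T'$-stable subvariety $Y$ lies in $\B_{X''}$ for every $X''$ on the segment from $X$ to $X'$, then restriction to $Y$ factors through specialization.

\subsection{A filtration on an induced ring}

Let $e$ be any nilpotent, and put $d=\dim\B_e$. By the Bala--Carter theorem, we may assume that $e$ is distinguished in a standard Levi subgroup $L$. This subgroup is a product of general linear groups and one group $G_0$ of the same type as $G$, and $e$ is regular in the general linear factors. So $K^L=H^*(\B^L_e)$ is the ring of Theorem~\ref{thm:distinguished} for $G_0$. Choose a cocharacter with centralizer $L$, and let $s\in\mathfrak t$ be its derivative.

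\begin{definition}[The filtered ring $Q$]
Let $Q=\Coind_{W_L}^WK^L$ be the ring of functions $f\colon W\to K^L$ with $f(uw)=uf(w)$ for $u\in W_L$. Let $v\in W$ and $x\in\mathfrak t^*$ act by
\[(vf)(w)=f(wv),\qquad (xf)(w)=\big(wx+\langle wx,s\rangle\big)f(w).\]
Let $Q^<$ be the sum of the isotypic components of $Q$ whose type $\chi$ satisfies $d(\chi)<d$. Define
\[Q_j=\{f\in Q: gf\in Q^<\text{ for every }g\in S\text{ of degree less than }d-j\}.\]
\end{definition}

\begin{theorem}\label{thm:levi}
The subspaces $Q_j$ form a multiplicative filtration of $Q$, and
\[H^*(\B_e)\cong\bigoplus_jQ_j/Q_{j-1}\]
as graded $S$-algebras with an action of $W$.
\end{theorem}

\begin{proof}
Let $T'\cong\C^*$ act through the chosen cocharacter. The ring $H^*_{T'}(\B_e)$ is free over $H^*_{T'}(\mathrm{pt})=\C[\tau]$. The fixed locus of $T'$ in $\B_e$ equals $\B_{e+as}$ for every $a\ne0$. So restriction to the fixed locus is a specialization map, and in particular it is $W$-equivariant. By the localization theorem and (G3), it identifies $H^*_{T'}(\B_e)/(\tau-1)$ with $Q$, with the stated actions.

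Let $Q'_j\subset Q$ be the image of the classes of degree at most $j$. This is a multiplicative filtration whose associated graded ring is $K(e)$. By (G5), we have $Q'_{d-1}=Q^<$. It follows that $Q'_j\subset Q_j$.

Conversely, let $f\in Q'_i\setminus Q'_{i-1}$ with $i>j$. By (G5), some $g\in S$ of degree $d-i$ multiplies the leading term of $f$ to a nonzero class of top degree. Then $gf\notin Q^<$, so $f\notin Q_j$.
\end{proof}

With (G3) and the Tanisaki presentation for the general linear factors, this determines the ring $K(X)$ for every $X\in\g$.

\subsection{Hessenberg varieties}

\begin{definition}[Hessenberg variety and spline ring]
Let $H\subset\g$ be a $B$-stable subspace that contains $\mathfrak b$. The \emph{Hessenberg variety} of $X$ and $H$ is
\[\Hess(X,H)=\{gB\in\B:\operatorname{Ad}(g^{-1})X\in H\}.\]
Let $M_H$ be the ring of functions $f\colon W\to S$ such that $w\alpha$ divides $f(w)-f(ws_\alpha)$ for all $w\in W$ and all positive roots $\alpha$ with $\g_{-\alpha}\subset H$. It is an $S$-algebra through the constant functions. The \emph{dot action} of $W$ is given by $(v\cdot f)(w)=v(f(v^{-1}w))$.
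\end{definition}

For regular $s\in\mathfrak t$, we have $M_H=H^*_T(\Hess(s,H))$ (see \cite{DPS}, \cite{GKM}, \cite{Ty}). The next lemma allows us to check identities at these points alone.

\begin{lemma}\label{lem:generic}
Let $u\colon\mathcal G\to\mathcal F$ be a morphism of $G$-equivariant complexes on $\g$. Suppose that the stalks of $\mathcal G$ have no odd cohomology, and that $\mathcal F$ is a finite direct sum of shifted summands of $\Spr$. If $u$ vanishes on the $T$-equivariant cohomology of the stalks at regular elements of $\mathfrak t$, then $u$ vanishes on the cohomology of every stalk.
\end{lemma}

\begin{proof}
We show that $u$ vanishes on $H^*_{T'}(\mathcal G_X)$ for every $X$ and every torus $T'$ that fixes $X$. We use induction on the dimension of $M=Z_G(X_s)$. Since the odd cohomology of $\mathcal G_X$ vanishes, we may take $T'$ to be a maximal torus of $Z_G(X)$. If $M$ is a torus, the claim is the hypothesis.

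Otherwise, it suffices to find nearby $T'$-fixed points $X'$ with smaller $M$ such that the specialization maps are jointly injective on $H^*_{T'}(\B_X)$. Indeed, they are then jointly injective for $\mathcal F$, and they commute with $u$.

\smallskip
\noindent\textbf{Case 1:} $T'$ is not central in $M$. Take $X'=X+s'$, with $s'$ small and generic in the Lie algebra of $T'$. Restriction to the fixed locus of $T'$ factors through specialization, and it is injective by the localization theorem.

\smallskip
\noindent\textbf{Case 2:} $T'$ is central in $M$. Then $X_n$ is distinguished in $M$. There are proper parabolic subalgebras $\mathfrak p\ni X_n$ of $\operatorname{Lie}M$ with the following property: no nonzero $W_M\ltimes S$-submodule of $H^*(\B^M_{X_n})$ restricts to zero on all of the varieties $Y_{\mathfrak p}=\{\mathfrak b'\subset\mathfrak p:X_n\in\mathfrak b'\}$. If $\B^M_{X_n}$ is a point, we take the Borel subalgebra that contains $X_n$. Otherwise we use Lemma~\ref{lem:detect}(3).

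For each $\mathfrak p$, take $X'=X+s'$, with $s'$ small and generic in the center of a Levi factor of $\mathfrak p$. The semisimple part of $X'$ has a smaller centralizer. The element $s'$ lies in every Borel subalgebra of $\mathfrak p$, so restriction to $Y_{\mathfrak p}$ factors through specialization. The joint kernel of the specialization maps is stable under $W$, $S$ and $H^*_{T'}(\mathrm{pt})$. By (G3) and the choice of the $\mathfrak p$, it is zero.
\end{proof}

\begin{theorem}\label{thm:hess}
For every $X\in\g$ and every $H$, there is an isomorphism of graded rings
\[H^*(\Hess(X,H))\cong\big(M_H\otimes_SK(X)\big)^W.\]
It is equivariant for the centralizer of $X$.
\end{theorem}

\begin{proof}
Let $\mathcal F$ be the direct image of the constant sheaf under $G\times_BH\to\g$. Its stalk at $X$ has cohomology $H^*(\Hess(X,H))$. By \cite{PS}, it is a direct sum of shifted summands of $\Spr$. We also use that $\Ext^*_G(\Spr,\Spr)=W\ltimes S$ \cite{L2}.

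Fix a regular $s\in\mathfrak t$. The $S$-module $H_T^*(\B_s)$ has a basis of characteristic functions $1_v$, for $v\in W$, and the Springer action is $w1_v=1_{vw^{-1}}$. Consider the evaluation maps
\[\Ext^*_G(\Spr,\mathcal F)\longrightarrow H^*_T(\mathcal F_s)=M_H,\qquad\theta\longmapsto\theta(1_{\mathrm{id}}),\]
\[\Ext^*_G(\Spr,\mathcal F)\otimes_{W\ltimes S}K(X)\longrightarrow H^*(\mathcal F_X).\]
Both are bijective when $\mathcal F$ is replaced by $\Spr$. Hence both are bijective for $\mathcal F$. Let $\theta_f$ be the morphism that corresponds to $f\in M_H$.

The action of $\theta_f$ on stalks does not depend on the regular element $s$, and $\theta_f$ is equivariant for the normalizer of $T$. Therefore $\theta_f(1_v)=v\cdot f$. It follows that $\theta_{xf}=\theta_f\circ x$ for $x\in S$, and that $\theta_{w\cdot f}=\theta_f\circ w^{-1}$ for $w\in W$. So the map
\[\Theta\colon M_H\otimes_SK(X)\to H^*(\Hess(X,H)),\qquad f\otimes a\mapsto\theta_f(a),\]
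is $W$-invariant, and it restricts to a bijection on the $W$-invariants.

We claim that for homogeneous $f,f'\in M_H$ and all $a,a'\in K(X)$,
\begin{equation}\label{eq:mult}
\theta_f(a)\,\theta_{f'}(a')=\sum_{w\in W}\theta_{f\,(w\cdot f')}\big(a\;w(a')\big).
\end{equation}
Cup products come from morphisms of complexes, so both sides are induced by morphisms from $\Spr\otimes\Spr$ to a shift of $\mathcal F$. By Lemma~\ref{lem:generic}, it suffices to check \eqref{eq:mult} in $T$-equivariant cohomology at $s$, with $a=1_v$ and $a'=1_{v'}$. There only the term $w=v^{-1}v'$ survives, and both sides equal $(v\cdot f)(v'\cdot f')$.

By \eqref{eq:mult}, invariant elements $b$ and $b'$ satisfy $\Theta(b)\Theta(b')=|W|\,\Theta(bb')$. So $\Theta/|W|$ is the required isomorphism. It is equivariant because the $\theta_f$ are.
\end{proof}

The invariants $M_H^W$ form a copy of $S$, where $g\in S$ corresponds to the function $\hat g\colon w\mapsto wg$. This gives a two-parameter family of ideals of the kind sought in \cite{MT}.

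\begin{corollary}
Let $e$ be distinguished of Jordan type $\lambda$, and put $I_{\lambda,H}=\{g\in S:\hat g\in I_{\chi(1)}M_H\}$. Then
\[H^*(\Hess(e,H))^A\cong S/I_{\lambda,H}.\]
The sum of the isotypic components of $H^*(\Hess(e,H))$ for the characters $\phi\ne1,\epsilon$ is an ideal of square zero.
\end{corollary}

\begin{proof}
By Theorem~\ref{thm:hess}, the $\phi$-isotypic component is $(M_H\otimes_SK_\phi)^W$. For $\phi=1$ this is $(M_H/I_{\chi(1)}M_H)^W$, by Corollary~\ref{cor:cyclic}. Taking $W$-invariants is exact, so this ring is $S/I_{\lambda,H}$. The second claim follows from Theorem~\ref{thm:squarezero}.
\end{proof}

\section{Open questions}

Theorem~\ref{thm:levi} holds for any reductive group, with the same proof. The proof of Theorem~\ref{thm:hess} uses the type of $G$ only in Case 2 of Lemma~\ref{lem:generic}. So the remaining problem concerns finitely many orbits.

\begin{question}
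What are the cohomology rings of the distinguished Springer fibers for the exceptional groups? Does the analogue of Lemma~\ref{lem:detect}(3) hold for them?
\end{question}

We describe the summands of $N$ as duals of trace modules, and we describe non-distinguished nilpotents through a filtration. One could hope for a more direct answer in both cases.

\begin{question}
What are minimal generators and relations for the $S$-modules $K_\phi$? For an arbitrary nilpotent, is $H^*(\B_e)$ spanned by a square-zero ideal together with the subring generated by the Chern classes and at most one further class?
\end{question}

\begin{question}
Which of these results hold over $\mathbb Z[1/2]$?
\end{question}

\end{document}
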